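# A uniform open image theorem for abelian varieties over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $g$ and $d$. We prove that only finitely many subgroups of $\mathrm{GL}_{2g}(\hat{\mathbb Z})$, up to conjugacy, occur as the Galois image of a $g$-dimensional abelian variety over the function field of a complex curve of gonality at most $d$. This gives the geometric analogue of Serre's uniformity conjecture and a Frey–Mazur theorem in every dimension. The same finiteness holds for the curves of bounded gonality in any variety carrying a polarizable integral variation of Hodge structure. The main step bounds the number of cusps of an arbitrary integral local system. It is proved with bounded holomorphic sections on infinite covers.

## 1. Introduction

For $\Delta\subset \mathrm{GL}_N(\mathbb Z)$, let $\overline\Delta$ be its closure in $\mathrm{GL}_N(\hat{\mathbb Z})$ and put $\operatorname{cl}(\Delta)=\overline\Delta\cap \mathrm{GL}_N(\mathbb Z)$. We call $\Delta$ *closed* if $\Delta=\operatorname{cl}(\Delta)$.

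Let $A$ be an abelian variety of dimension $g$ over the function field $\mathbb C(B)$ of a complex curve. It extends to a family over an open subset of $B$, with monodromy group $\Gamma_A\subset \mathrm{GL}(H_1(A,\mathbb Z))$. The image of the absolute Galois group of $\mathbb C(B)$ on the adelic Tate module is $\overline\Gamma_A$.

### Previous results

Ellenberg, Hall and Kowalski [EHK] fix one family over a curve. They use expansion in Cayley graphs to show that covers of the base on which the mod $\ell$ monodromy drops have large gonality. Cadoret and Tamagawa [CT] prove $\ell$-adic results of the same kind. In both cases the bounds depend on the family, and [EHK, §6.3] asks what happens over bases of higher dimension.

Bounds independent of the family were known in the following cases.

* For elliptic curves, the index of the Galois image is bounded in terms of the gonality (Abramovich [Ab]; see also Cojocaru–Hall [CH]).
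* For pairs of elliptic curves, Bakker and Tsimerman [BT1] proved the geometric Frey–Mazur conjecture.
* In all dimensions, full level structures are bounded (Nadel [Na], Hwang–To [HT]). Brunebarbe [Br] proved gonality and general type theorems for the full level covers attached to any variation of Hodge structure.
* Rational torsion is bounded in terms of $g$ and the gonality, if there is no constant part. This was proved in [BT2] for real multiplication by a fixed field, and in general by Looper and Yap [LY]. Gao and Gu [GG] gave explicit bounds. Memariansorkhabi [Me] treats higher-dimensional bases for real multiplication.

The results valid in all dimensions exclude particular subgroups, namely principal congruence subgroups and stabilizers of torsion points. We treat all subgroups at once.

### New results

**Theorem A.** *For all $g,d\ge1$ there are finitely many groups $\Lambda_1,\dots,\Lambda_t\subset \mathrm{GL}_{2g}(\mathbb Z)$, each arithmetic in its Zariski closure, with the following property. If $B$ has gonality at most $d$ and $A/\mathbb C(B)$ is an abelian variety of dimension $g$, then in a suitable basis of $H_1(A,\mathbb Z)$ we have $\overline\Gamma_A=\overline\Lambda_i$ for some $i$.*

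There is no hypothesis on the polarization, endomorphisms, height or bad reduction of $A$.

**Corollary 1.** *There is $c=c(g,d)$ such that the following hold for all such $B$ and $A$.*

**(a)** *(Uniform open image.) Let $G$ be the Zariski closure of $\Gamma_A$. Then $[\overline{G(\mathbb Z)}:\overline\Gamma_A]\le c$. In particular, if $A$ is principally polarized and $G=\mathrm{Sp}_{2g}$, the Galois image has index at most $c$ in $\mathrm{Sp}_{2g}(\hat{\mathbb Z})$, and it surjects onto $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for all primes $\ell>c$.*

**(b)** *(Frey–Mazur.) Let $A'/\mathbb C(B)$ be an abelian variety with $A[m]\cong A'[m]$ as Galois modules for some integer $m>c$. Then the local systems $H_1(A,\mathbb Q)$ and $H_1(A',\mathbb Q)$ are isomorphic. If the commutant of $\Gamma_A$ is a product of totally real fields, then $A$ and $A'$ are isogenous.*

Some hypothesis is needed for the last sentence, because of Faltings' non-rigid families [Fa].

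Over number fields we obtain a version of [EHK, Theorem 4] in which the constant no longer depends on the family, the base curve or the field.

**Corollary 2.** *Let $U$ be a smooth geometrically connected curve over a number field $k$. Let $\mathcal A\to U$ be a principally polarized abelian scheme with monodromy Zariski dense in $\mathrm{Sp}_{2g}$, and let $m\geq1$. For all but finitely many $t\in U(\bar k)$ of degree at most $d$ over $k$, the Galois image on $\mathcal A_t[m]$ meets $\mathrm{Sp}_{2g}(\mathbb Z/m)$ in a subgroup of index at most $c(g,2d)$.*

Theorem A follows from a statement in any weight. A *variation* means a polarizable variation of pure Hodge structure on a local system of free $\mathbb Z$-modules.

**Theorem B.** *Let $\mathbb V$ be a variation of rank $N$ on a smooth connected quasi-projective variety $S$, and let $d\geq 1$. Let $C\to S$ range over all morphisms from smooth connected curves of gonality at most $d$, and let $\Gamma_C$ be the monodromy group of $\mathbb V|_C$. Then the groups $\operatorname{cl}(\Gamma_C)$ form finitely many $\mathrm{GL}_N(\mathbb Z)$-conjugacy classes.*

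The method also applies to bases of any dimension.

**Theorem C.** *For each $g$ there is $c(g)$ with the following property. Let $W$ be a smooth connected variety carrying a principally polarized abelian scheme of relative dimension $g$, with generically finite moduli map. If its monodromy group $\Gamma_W$ is Zariski dense in $\mathrm{Sp}_{2g}$ and $[\mathrm{Sp}_{2g}(\hat{\mathbb Z}):\overline\Gamma_W]>c(g)$, then $W$ is of general type.*

These results rest on the following theorem, which involves no Hodge theory. Let $\bar X$ be a smooth connected projective variety of positive dimension, $D$ a simple normal crossing divisor, and $L$ an ample line bundle. Let $\mathbb V$ be a local system on $X=\bar X\setminus D$ with monodromy group $\Gamma\subset \mathrm{GL}_N(\mathbb Z)$.

Consider a morphism $f:\bar W\to\bar X$ from a smooth connected projective variety, with image not contained in $D$. Let $\Gamma_f$ be the monodromy group of $f^*\mathbb V$. Let $B_f$ be the sum of the prime divisors of $\bar W$ around which $f^*\mathbb V$ has nontrivial monodromy.

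**Theorem D.** *For every $\varepsilon>0$ there are a proper closed subset $Z\subset\bar X$ containing $D$, and a finite set $\mathcal N$ of nontrivial closed subgroups of $\mathrm{GL}_N(\mathbb Z)$, stable under $\Gamma$-conjugation, with the following property. If $f(\bar W)\not\subset Z$ and $\operatorname{cl}(\Gamma_f)$ contains no member of $\mathcal N$, then $\varepsilon f^*L-B_f$ is pseudoeffective.*

For a curve, the conclusion says that at most $\varepsilon\deg f^*L$ punctures have nontrivial monodromy. Our proofs give no explicit constants.

### Method

The Arakelov inequality forces a rational curve to have many punctures, and Theorem D says that it has few. This opposition is the strategy of [Na, HT, BT2, Br]. The new part is the proof of Theorem D.

We build an almost plurisubharmonic function with poles along the boundary, on the infinite cover of $X$ whose fibre is the set of all closed subgroups of $\mathrm{GL}_N(\mathbb Z)$. A first attempt has too much negative curvature. At a minimal subgroup where it fails, the failure is confined to a compact set. If that subgroup has infinitely many conjugates, the failure can be repaired by a compactly supported correction (§§3–5). The correction creates new failures only at strictly larger subgroups. An ascending chain condition (§2) makes the process stop (§6).

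The use of holomorphic sections on infinite covers is inspired by Napier and Ramachandran's proof of Nori's weak Lefschetz theorem [NR]. Lemma 4.2 adapts the bumping method of Andreotti and Grauert [AG].

## 2. Closed subgroups

Write $H_\Delta$ for the identity component of the Zariski closure of $\Delta\subset \mathrm{GL}_N(\mathbb Z)$. The groups $\Delta$ and $\operatorname{cl}(\Delta)$ have the same Zariski closure. If $\Delta\equiv1\pmod{15}$, this Zariski closure is connected, since its component group is both a $3$-group and a $5$-group. Hence in general
$$[\Delta:\Delta\cap H_\Delta]\le|\mathrm{GL}_N(\mathbb Z/15)|.\tag{2.1}$$

We use the following facts from [PR, Ch. 4]. Arithmetic groups are finitely generated and have finitely many conjugacy classes of finite subgroups. A surjective homomorphism of $\mathbb Q$-groups maps arithmetic groups onto arithmetic groups.

We also use Nori's strong approximation theorem [No, Theorem 5.4]: a finitely generated Zariski dense group of integral points of a connected, simply connected, perfect $\mathbb Q$-group has open closure in the finite adelic points.

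**Lemma 2.1.** *Let $P\subset \mathrm{GL}_N$ be a connected perfect $\mathbb Q$-group and let $\Delta\subset P(\mathbb Z)$ be Zariski dense. Then $\operatorname{cl}(\Delta)$ has finite index in $P(\mathbb Z)$. Moreover, for some $e\geq1$, the group $\overline\Delta$ contains $x^e$ for all $x\in P(\hat{\mathbb Z})$.*

*Proof.* We may replace $\Delta$ by a finitely generated Zariski dense subgroup. Let $\pi:\tilde P\to P$ be the simply connected cover, and let $\tilde K\subset\tilde P(\mathbb A_f)$ be the preimage of $P(\hat{\mathbb Z})$. It is compact and open.

The arithmetic group $\tilde K\cap\tilde P(\mathbb Q)$ maps onto a subgroup of finite index in $P(\mathbb Z)$. The preimage of $\Delta$ in it is finitely generated and Zariski dense. By Nori's theorem, $\overline\Delta$ contains a subgroup of finite index in $\pi(\tilde K)$. Both assertions follow, since $\pi(\tilde K)$ contains the $|\ker\pi|$-th power of every element of $P(\hat{\mathbb Z})$. ∎

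**Lemma 2.2.** *Every ascending chain of closed subgroups $\Delta_i\subset\mathrm{GL}_N(\mathbb Z)$ stabilizes.*

*Proof.* We may assume that $H=H_{\Delta_i}$ is constant and, by (2.1), that $\Delta_i\subset H$. Let $P$ be the last term of the derived series of $H$. The groups $\Delta_i\cap P$ are closed and Zariski dense in $P$. By Lemma 2.1 they have finite index in $P(\mathbb Z)$, so they stabilize. The group $H(\mathbb Z)/P(\mathbb Z)$ is solvable and arithmetic, hence polycyclic. So the images of the $\Delta_i$ in it also stabilize. ∎

Let $\Gamma\subset \mathrm{GL}_N(\mathbb Z)$. Call a family of subgroups of $\Gamma$ *$\Gamma$-bounded* if there is a finite list of groups $\Theta$ with this property: each member of the family has a $\Gamma$-conjugate $\Delta$ such that some listed $\Theta$ lies in $\operatorname{cl}(\Delta)$ and has Zariski closure $H_\Delta$.

**Lemma 2.3.** *In a bounded family with all $H_\Delta$ semisimple, the groups $\operatorname{cl}(\Delta)$ form finitely many $\mathrm{GL}_N(\mathbb Z)$-conjugacy classes.*

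*Proof.* Fix $\Theta$, and hence $H=H_\Delta$. By Lemma 2.1 there are finitely many possibilities for $\Delta_0=\operatorname{cl}(\Delta)\cap H$. Fix one, and let $\Gamma'$ be its normalizer in $\mathrm{GL}_N(\mathbb Z)$.

The group $H(\mathbb Z)$ has finitely many subgroups of each index, so $\Gamma'$ is arithmetic in the normalizer $N(H)$. Thus $\Gamma'/\Delta_0$ maps with finite kernel onto an arithmetic subgroup of $N(H)/H$. It therefore has finitely many conjugacy classes of finite subgroups. The group $\operatorname{cl}(\Delta)/\Delta_0$ is one of these finite subgroups. ∎

**Lemma 2.4.** *Let $G$ be the Zariski closure of $\Gamma$, and assume $G^0$ is semisimple. Let $r:G\to \mathrm{GL}_{N'}$ be a $\mathbb Q$-representation with $r(\Gamma)$ integral. Put $G_1=(\ker r)^0$, and let $\Theta_1\subset G_1(\mathbb Z)$ be Zariski dense. Let $\mathcal F$ be a family of subgroups $\Delta\subset\Gamma$ with $\Theta_1\subset\operatorname{cl}(\Delta)$. If the groups $r(\Delta)$ form an $r(\Gamma)$-bounded family, then $\mathcal F$ is $\Gamma$-bounded.*

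*Proof.* By Lemma 2.1 there is $e$ such that every $\overline\Delta$ contains all $e$-th powers in $(\ker r)(\hat{\mathbb Z})$. This property is invariant under $\Gamma$-conjugation. After conjugating, we may assume that $\operatorname{cl}(r(\Delta))$ contains a fixed group $\Theta'$ with Zariski closure $H'=r(H_\Delta)$.

Let $G_2$ be the connected normal subgroup of $G^0$ complementary to $G_1$. It commutes with $\ker r$. We have $H_\Delta=G_1H_2$, where $H_2=(G_2\cap r^{-1}H')^0$ maps isogenously onto $H'$. The group $\Theta_2=H_2(\mathbb Z)\cap r^{-1}\Theta'$ is Zariski dense in $H_2$.

For $x\in\Theta_2$ there is $z\in(\ker r)(\hat{\mathbb Z})$ with $xz\in\overline\Delta$. Then $x^e=(xz)^ez^{-e}\in\overline\Delta$. So the $e$-th powers of the elements of $\Theta_1\cup\Theta_2$ generate a fixed subgroup of $\operatorname{cl}(\Delta)$ with Zariski closure $H_\Delta$. ∎

## 3. Coverings and potentials

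In §§3–5, $\bar Y$ is a smooth connected projective variety of dimension $n\ge1$, $D$ is a simple normal crossing divisor, and $Y=\bar Y\setminus D$. We fix a covering space $p:\hat Y\to Y$, possibly disconnected and of infinite degree.

We put $dd^c=\frac i\pi\partial\bar\partial$. A *rational form* is the curvature form of a smooth Hermitian $\mathbb Q$-line bundle on $\bar Y$. We usually omit pullbacks from the notation.

A *chart* is a coordinate polydisc $U\subset\bar Y$ in which $D=\{z_1\cdots z_r=0\}$. We take the $z_i$ to be rational functions that are coordinates near $\bar U$. A *sheet* over $U$ is a component of $p^{-1}(U\setminus D)$. It is *trivial* if it has degree one.

Let $\hat Y^+\to\bar Y$ be the étale space of the sheaf
$$U\mapsto\{\text{sections of }p\text{ over }U\setminus D\}.$$
It is obtained by filling in trivial sheets across $D$. It is a Hausdorff complex manifold, locally isomorphic to $\bar Y$, and $\hat Y$ is a dense open subset. Compactness gives:

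**(3.1)** *If $K\subset\hat Y^+$ is compact, then over any sufficiently small chart $U$ centred at a given point, $K$ is contained in finitely many sections $U\to\hat Y^+$.*

An *alteration* is a pair $(\bar Y',D')$ of the same kind, with a surjective generically finite morphism $\bar Y'\to\bar Y$ such that $D'$ contains the preimage of $D$. We give it the pulled-back covering. The space $\hat Y^+\times_{\bar Y}\bar Y'$ is open in $\hat Y'^+$. Hence compact sets pull back to compact sets, and compactly supported functions pull back after extension by zero. Big classes pull back to big classes.

A *potential* is a compactly supported function $\psi:\hat Y^+\to[-\infty,\infty)$ that is locally of the form
$$c\log\sum_j b_j|f_j|^2 .$$
Here $c\in\mathbb Q_{>0}$, the sum is finite, the $b_j$ are smooth and positive, and the $f_j$ are holomorphic and not all zero. Sums and pullbacks of potentials are potentials. A potential is *divisorial* if it is locally of the form
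$$\sum_{i\le r}a_i\log|z_i|+\text{smooth},\qquad a_i\in\mathbb Q_{\ge0}.\tag{3.2}$$

**Lemma 3.1.** *Every potential becomes divisorial on some alteration.*

*Proof.* Choose an integer $q$ that clears the denominators of the finitely many constants $c$ needed. Locally $q\psi=\log\sum b_j|f_j|^2$, with new $b_j$ and $f_j$. The integral closure of the ideal $(f_j)$ is $\{f:|f|^2=O(e^{q\psi})\}$. These closures therefore define a coherent ideal on $\hat Y^+$, trivial outside a compact set.

By (3.1), its product over the fibres is a nonzero coherent ideal on $\bar Y$. On a log resolution of this ideal and $D$, the product is locally generated by a monomial. The same then holds for each factor, and hence for each ideal $(f_j)$. ∎

A function $\varphi$ on $\hat Y$ has *finite type* if every point of $\bar Y$ has a chart $U$ and finitely many functions of the form (3.2) on $U$, such that $\varphi$ equals one of them on each sheet over $U$.

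## 4. Bounded sections on infinite covers

We work with sup norms, because constant functions on infinite sheets must be allowed.

### The local equation

Let $U$ be a chart and $\Phi$ a smooth function near $\bar U$. For a $(0,q)$-form $f$ on a covering of $U\setminus D$, put
$$\|f\|_{k\Phi}=\max_{|I|\le n^2}\ \operatorname{ess\,sup}\ |\partial_{\bar z}^If|\,e^{-k\Phi}.$$
Only antiholomorphic derivatives occur. They are taken coefficientwise, in the sense of distributions.

**Lemma 4.1.** *Suppose $\Phi$ is convex, and let $\eta>0$. There is $C$ such that, for every $k\ge1$ and every covering of $U\setminus D$, there is a linear operator $f\mapsto v$ on $\bar\partial$-closed $(0,1)$-forms of finite norm with*
$$\bar\partial v=f,\qquad\|v\|_{k\Phi}\le Ce^{\eta k}\|f\|_{k\Phi}.$$

*Proof.* We construct an operator on the universal cover that commutes with deck transformations. After rescaling, this cover is a product of unit discs and upper half-planes $\mathbb H$, with $z=e^{i\tau}$ on $\mathbb H$.

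In one variable, $\partial/\partial\bar z$ has a right inverse $T$ that is bounded on $L^\infty$. On the disc, take the Cauchy transform. On $\mathbb H$, take
$$Tf(\tau)=\frac1\pi\int_{\mathbb H}\Big(\frac1{\tau-\zeta}-\frac1{\tau-\bar\zeta}\Big)\,(-ie^{-i\bar\zeta})\,f(\zeta)\,dA(\zeta).$$
The first factor is bounded by $2/|\tau-\zeta|$ and also by $2\operatorname{Im}\zeta/|\tau-\zeta|^2$. The second has modulus $e^{-\operatorname{Im}\zeta}$. So $T$ is bounded. It commutes with real translations.

Let $t_i$ be contraction with $\partial/\partial\bar z_i$ followed by $T$ in the $i$-th variable. Put $d_i=d\bar z_i\wedge\partial/\partial\bar z_i$ and $P_i=1-d_it_i-t_id_i$. The operator $P_i$ commutes with $\bar\partial$ and kills forms containing $d\bar z_i$. Hence $\mathcal H=\sum_iP_1\cdots P_{i-1}t_i$ satisfies
$$\bar\partial\mathcal H+\mathcal H\bar\partial=1-P_1\cdots P_n=1\quad\text{in positive degrees}.$$
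It is bounded in the unweighted norms, with a loss of at most $n-1$ derivatives.

Choose a finite partition of unity $(\chi_a)$ on $\bar U$ whose supports have diameter at most $\rho$. Let $\ell_a$ be a complex affine function whose real part is tangent to $\Phi$ at a point of $\operatorname{supp}\chi_a$. The operators $\mathcal H_a=e^{k\ell_a}\mathcal He^{-k\ell_a}$ satisfy the same homotopy identity. Put
$$f_{a_1\dots a_q}=\bar\partial\chi_{a_1}\wedge\dots\wedge\bar\partial\chi_{a_q}\wedge f,$$
$$F_q=\sum\mathcal H_{a_1}\cdots\mathcal H_{a_q}f_{a_1\dots a_q},\qquad v_q=\sum\mathcal H_{a_0}\cdots\mathcal H_{a_q}(\chi_{a_0}f_{a_1\dots a_q}).$$
Move $\bar\partial$ through the operators in $v_q$. The term that omits $\mathcal H_{a_0}$ is $F_q$, since $\sum\chi_a=1$. The terms that omit another $\mathcal H_{a_i}$ vanish, since $\sum\bar\partial\chi_a=0$. Thus
$$\bar\partial v_q=F_q+(-1)^{q+1}F_{q+1}.$$
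We have $F_0=f$ and $F_n=0$. So a signed sum $v$ of $v_0,\dots,v_{n-1}$ solves $\bar\partial v=f$. At most $n(n-1)+1$ derivatives of $f$ are used.

In a nonzero term the supports of the $\chi_{a_i}$ meet. The functions $\operatorname{Re}\ell_{a_i}$ then differ by $O(\rho)$ on all of $U$, and they are within $O(\rho)$ of $\Phi$ on the common support. By convexity, $\operatorname{Re}\ell_{a_0}\le\Phi$ everywhere. Therefore
$$|v|e^{-k\Phi}\le C_\rho e^{O(\rho)k}\|f\|_{k\Phi}.$$
Take $\rho$ small. The antiholomorphic derivatives of $v$ are coefficients of $f$ or their derivatives, so they are bounded as well. ∎

### The global equation

For the rest of this section we assume:

**(P)** *$M$ is a Hermitian $\mathbb Q$-line bundle on $\bar Y$ with curvature $\theta$, the function $\varphi$ has finite type, and $K\subset\hat Y^+$ is compact. On $\hat Y\setminus K$, the form $\theta+dd^c\varphi$ is bounded below by a Kähler form from $\bar Y$.*

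The integer $k$ is always divisible enough that $M^k$ is a line bundle and that $ka_i\in\mathbb Z$ for all the coefficients $a_i$ of $\varphi$. For a section $s$ of $M^k$ on $\hat Y$, put $|s|_k=\|s\|e^{-k\varphi}$.

Every point is the centre of arbitrarily small *good charts* $U$, meaning charts with the following properties.

* Only finitely many sheets over $U$ meet $K$, and these are trivial. We call them *exceptional*.
* On each sheet, $M^k$ has a holomorphic frame of norm $e^{-k\Phi}$. Here $\Phi$ belongs to a finite list of smooth functions near $\bar U$, independent of $k$.
* On non-exceptional sheets, $\Phi$ has positive definite real Hessian on $\bar U$.

The first property follows from (3.1). For the other two, multiply a frame from $U$ by $\prod z_i^{ka_i}e^{kQ}$. The holomorphic quadratic polynomial $Q$ is chosen to remove the pluriharmonic part of the second-order Taylor polynomial of the weight.

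Fix a cover by good charts $U_1,\dots,U_A$. For $M^k$-valued forms on $\hat Y$, let $\|\cdot\|$ be the supremum of the norms $\|\cdot\|_{k\Phi}$ over all sheets of these charts. Changes of frame are holomorphic, so they commute with antiholomorphic derivatives. Consequently the norms from different charts are comparable on overlaps, with constants independent of $k$. Let $\mathcal Z_k$ be the Banach space of closed $(0,1)$-forms of finite norm.

**Lemma 4.2.** *Let $\eta>0$. For all large $k$ there is a subspace of finite codimension in $\mathcal Z_k$ on which $\bar\partial v=f$ has a solution with $\|v\|\le e^{\eta k}\|f\|$.*

*Proof.* For a bounded operator $T$, let $\nu(T)$ be the infimum of the norms of its restrictions to closed subspaces of finite codimension. This quantity is subadditive and submultiplicative, and it vanishes on compact operators.

Choose $b_\alpha\in C_c^\infty(U_\alpha)$ with $b_\alpha\geq0$ and $\sum b_\alpha=b$, a positive constant. Scale them so that every $\Phi-b_1-\dots-b_\alpha$ is convex on non-exceptional sheets. These weights define norms
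$$\|\cdot\|=\|\cdot\|_0\le\|\cdot\|_1\le\dots\le\|\cdot\|_A=e^{bk}\|\cdot\|.$$
Choose $\chi_\alpha\in C_c^\infty(U_\alpha)$ equal to $1$ near $\operatorname{supp}b_\alpha$. Fix $\eta'>0$ with $A\eta'<\min(b,\eta)$.

Given $f\in\mathcal Z_k$, solve $\bar\partial v_\alpha=f$ over $U_\alpha$ by Lemma 4.1. On non-exceptional sheets, use the weight of $\|\cdot\|_{\alpha-1}$ and the loss $\eta'$. On exceptional sheets, use the weight $0$.

On an exceptional sheet, the operator $f\mapsto v_\alpha$ is compact after restriction to a relatively compact subset of $U_\alpha$. Indeed, the sheet is $U_\alpha\setminus D$, and the derivatives $\partial_{\bar z}^Iv_\alpha$ are bounded for $|I|\le n^2+1$. The differential relations between these bounded functions extend across $D$, which has real codimension two. A bounded family of functions with bounded $\bar\partial$ is locally equicontinuous, by the Bochner–Martinelli formula. Compactness follows from Arzelà–Ascoli.

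Define
$$S_\alpha f=\chi_\alpha v_\alpha,\qquad R_\alpha f=f-\bar\partial S_\alpha f=(1-\chi_\alpha)f-v_\alpha\bar\partial\chi_\alpha .$$
There are finitely many exceptional sheets, so $\nu(S_\alpha)$ and $\nu(R_\alpha)$ are at most $Ce^{\eta'k}$ for the norm $\|\cdot\|_{\alpha-1}$. The closed form $R_\alpha f$ vanishes near $\operatorname{supp}b_\alpha$. Hence the same bound holds for $R_\alpha$ as a map from $\|\cdot\|_{\alpha-1}$ to $\|\cdot\|_\alpha$.

Put $R=R_A\cdots R_1$ and $S=\sum_\alpha S_\alpha R_{\alpha-1}\cdots R_1$. Then $\bar\partial S=1-R$. In the original norm,
$$\nu(R)\le Ce^{(A\eta'-b)k},\qquad\nu(S)\le Ce^{A\eta'k}.$$
So for large $k$ there is a closed subspace $\mathcal W$ of finite codimension on which $R$ has norm at most $\frac12$ and $S$ has norm at most $\frac12e^{\eta k}$.

For $0\le t\le1$, the operator $1-tR$ is bounded below on $\mathcal W$, so it is semi-Fredholm. The index of semi-Fredholm operators is locally constant, so $1-R$ is Fredholm. Hence $(1-R)\mathcal W$ has finite codimension. For $f=(1-R)w$ with $w\in\mathcal W$, take $v=Sw$. ∎

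### Where sections are small

Put
$$E_k(x)=\sup\{|s|_k(x): s\in H^0(\hat Y,M^k),\ \sup|s|_k\le1\},$$
$$\mathcal B_k=(K\cap\hat Y)\cup\{E_k<1/20\}.$$

**Lemma 4.3.** *Let $Q$ be a compact subset of an open set $\Omega\subset\bar Y$. For all large $k$, every holomorphic function $h$ on $p^{-1}(\Omega\setminus D)$ with $\operatorname{Re}h\ge1$ is bounded on $\mathcal B_k\cap p^{-1}(Q)$.*

*Proof.* Cutting $Q$ into finitely many pieces, we may assume that $\Omega$ is a good chart. On a trivial sheet, $1/h$ extends holomorphically across $D$. The extension has no zeros, by the minimum principle for its real part. So $h$ is bounded over $Q$ on the exceptional sheets.

Suppose $h$ is unbounded on $\mathcal B_k\cap p^{-1}(Q)$. For any $J$ we can then choose points $x_1,\dots,x_J$ of this set, on non-exceptional sheets, such that $t_j=|h(x_j)|$ satisfies $t_{j+1}\ge100\,t_j$. Put
$$g_j=\frac{4t_jh}{(t_j+h)^2}.$$
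Since $\operatorname{Re}h>0$, we have $|g_j|\le4\min(|h|/t_j,\,t_j/|h|)$. It follows that
$$\sum_j|g_j|\le9,\qquad|g_j(x_j)|\ge1,\qquad\sum_{i\ne j}|g_i(x_j)|\le\tfrac1{10}.$$

On the sheet of $x_j$, let $\sigma_j$ be the frame multiplied by $e^{k\ell_j}$, where $\ell_j$ is complex affine and $\operatorname{Re}\ell_j$ is tangent to $\Phi$ at $p(x_j)$. Put $\sigma_j=0$ on the other sheets. Strict convexity gives
$$|\sigma_j|_k(x_j)=1,\qquad|\sigma_j|_k\le e^{-ck|z-z(x_j)|^2}.$$
Fix $\chi\in C_c^\infty(\Omega,[0,1])$ equal to $1$ near $Q$. For $\sigma=\chi\sum c_jg_j\sigma_j$ we obtain
$$\|\bar\partial\sigma\|\le Ce^{-c'k}\max|c_j|,$$
where $C$ and $c'>0$ do not depend on $k$, $h$ or $J$.

Apply Lemma 4.2 with $\eta=c'/2$, and take $J$ larger than the codimension in that lemma. There are then coefficients with $\max|c_j|=1$ for which $\bar\partial v=\bar\partial\sigma$ has a solution with $|v|_k\le Ce^{-c'k/2}$. For large $k$ this is at most $1/10$.

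The section $s=\sigma-v$ is holomorphic, and $\sup|s|_k\le10$. At an index $j$ with $|c_j|=1$ we have $|s|_k(x_j)\ge8/10$. This contradicts $E_k(x_j)<1/20$. ∎

## 5. Compactly supported corrections

**Proposition 5.1.** *Suppose every component of $\hat Y$ has infinite degree over $Y$. Let $\theta$ be a rational form, $\varphi$ a function of finite type and $K\subset\hat Y^+$ a compact set, with*
$$\theta+dd^c\varphi\ge0\quad\text{on }\hat Y\setminus K .$$
*Let $\beta$ be a big class on $\bar Y$. Then there are an alteration $\bar Y'$, a divisorial potential $\psi$ on $\hat Y'^+$ and a rational form $\kappa\ge0$ on $\bar Y'$, such that $\beta-[\kappa]$ is big and*
$$\theta+\kappa+dd^c(\varphi+\psi)\ge0\quad\text{on all of }\hat Y'.$$

*Proof.* We may assume that $K$ meets $\hat Y$. Choose a rational Kähler form $\kappa_1$ with $\beta-2[\kappa_1]$ big. Choose charts $U_1,\dots,U_A$, compact sets $Q_\alpha\subset U_\alpha$ covering $\bar Y$, and functions $\chi_\alpha\in C_c^\infty(U_\alpha,[0,1])$ equal to $1$ on $Q_\alpha$. Fix $\delta>0$ so small that
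$$6\delta A\,(\pm dd^c\chi_\alpha+d\chi_\alpha\wedge d^c\chi_\alpha)\le\kappa_1\quad\text{for all }\alpha.\tag{5.1}$$

**Step 1: finitely many sheets.** Apply Lemma 4.3 to $\theta+\kappa_1$ and each pair $Q_\alpha\subset U_\alpha$, with a large $k_1>2\delta^{-1}\log40$. Call the resulting set $\mathcal B^{(1)}$. Taking $h$ locally constant shows that only finitely many sheets $V$ over $U_\alpha$ meet $\mathcal B^{(1)}$ above $Q_\alpha$. Let $\mathcal V$ be the finite set of these pairs $(\alpha,V)$.

**Step 2: the alteration.** A pair $(\alpha,V)\in\mathcal V$ determines a subgroup $\Pi$ of $\pi_1(U_\alpha\setminus D)=\mathbb Z^r$. Let $\Pi^{\rm sat}$ be its saturation, and let $(m_l)$ be a basis of its annihilator in $\mathbb Z^r$. Each rational function $w_l=z^{m_l}$ has a single-valued logarithm $h_l$ on $V$.

Choose $e$ with $e\Pi^{\rm sat}\subset\Pi$ for all the pairs. Choose an alteration $\bar Y'$ on which the boundary coordinates $z_i$ of all the $U_\alpha$ have rational $e$-th roots, and on which all the $w_l$ are morphisms to $\mathbb P^1$. We claim:

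**(5.2)** *For compact $Q\subset U_\alpha$ and $R>0$, the points of $\hat Y'$ that lie over $V$ and over $Q$, and satisfy $|h_l|\le R$ for all $l$, form a relatively compact subset of $\hat Y'^+$.*

We check this near a point $y'\in\bar Y'$ above $Q$. If some $w_l(y')$ is $0$ or $\infty$, the set is empty over a neighbourhood of $y'$. Otherwise all the $w_l$ are units on a small chart $U'$ about $y'$. The image of $\pi_1(U'\setminus D')$ in $\mathbb Z^r$ then lies in
$$\Pi^{\rm sat}\cap e\mathbb Z^r=e\Pi^{\rm sat}\subset\Pi .$$
So the sheets over $U'$ that lie over $V$ are trivial, and they are indexed by $\mathbb Z^r/\Pi$. Translation by $a\in\mathbb Z^r/\Pi$ changes $h_l$ by $2\pi i\langle m_l,a\rangle$. The map $a\mapsto(\langle m_l,a\rangle)_l$ has finite kernel. Hence only finitely many of these sheets meet our set near $y'$. This proves (5.2).

**Step 3: a relatively compact bad set.** Choose a rational Kähler form $\kappa_2$ on $\bar Y'$ with $\beta-2[\kappa_1]-[\kappa_2]$ big. Apply Lemma 4.3 on $\bar Y'$ to $\theta+\kappa_1+\kappa_2$ and the preimage $K'$ of $K$, with $k_2$ a large multiple of $k_1$. Call the resulting set $\mathcal B^{(2)}$.

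For $(\alpha,V)\in\mathcal V$, each $h_l$ is bounded on the part of $\mathcal B^{(2)}$ over $V$ and $Q_\alpha$. To see this, split the preimage of $Q_\alpha$ into the compact sets $|w_l|\le1$ and $|w_l|\ge1$. Near these sets, use the functions $2-h_l$ and $2+h_l$ respectively over $V$, and the constant $1$ over the other sheets.

Let $\mathcal B\subset\hat Y'$ be the intersection of $\mathcal B^{(2)}$ with the preimage of $\mathcal B^{(1)}$. It contains $K'\cap\hat Y'$.

**Step 4: a cutoff.** Fix a smooth function $G:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large integer $T$, put
$$G_V=\prod_lG\big(T^{-1}\log(1+|h_l|^2)\big),\qquad\chi=\sum_{(\alpha,V)\in\mathcal V}\mathbf 1_V\,\chi_\alpha G_V .$$
On a trivial sheet over $V$, the function $w_l$ has a logarithm. It is therefore a unit, and $h_l$ extends across $D'$. Thus $\chi$ is smooth on $\hat Y'^+$. It has compact support by (5.2). By Step 3, $\chi\ge1$ on $\mathcal B$ when $T$ is large.

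The forms $dG_V\wedge d^cG_V$ and $\pm dd^cG_V$ are bounded above by
$$\frac CT\sum_l\frac{i\,dh_l\wedge d\bar h_l}{1+|h_l|^2},$$
and they are supported where all $|h_l|\le e^T$. The form
$$\frac{i\,dw\wedge d\bar w}{|w|^2(1+\log^2|w|)}$$
has finite mass on $\mathbb C^*$. So on $\{|\log|w||\le e^T\}$ it is bounded by a smooth positive form $\mu_T$ on $\mathbb P^1$ whose total mass is an integer independent of $T$.

At any point, at most one sheet over each $U_\alpha$ contributes to $\chi$. Using (5.1) and Cauchy–Schwarz, we get
$$6\delta\,dd^c\chi\le\kappa_1+\kappa_3,\qquad\kappa_3=\frac{C'}T\sum_{\mathcal V,\,l}w_l^*\mu_T,\tag{5.3}$$
with an integer $C'$ independent of $T$. The class of $\kappa_3$ tends to zero as $T\to\infty$. Put $\kappa=2\kappa_1+\kappa_2+\kappa_3$, and fix $T$ so large that $\beta-[\kappa]$ is also big.

**Step 5: gluing.** Let $O=\{\chi>1/2\}$. Its boundary is compact and has a neighbourhood disjoint from $\mathcal B$. So at each point of $\hat Y'$ near $\partial O$, some section from Step 1 or Step 3, of sup norm at most $1$, has norm at least $1/20$.

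In the frames of §4, these sections are locally uniformly bounded holomorphic functions. Their norms therefore extend equicontinuously to $\hat Y'^+$. By compactness there are finitely many such sections $s_1,\dots,s_J$ whose largest norm exceeds $1/40$ everywhere on $\partial O$.

Put $u_j=k^{-1}\log|s_j|_k$, with $k=k_1$ or $k_2$ as appropriate. Then $u_j\le0$, and $\max u_j>-\delta/2$ on $\partial O$. For $q$ a large multiple of $k_2$, the function
$$u=\frac1{2q}\log\Big(\frac1J\sum_je^{2qu_j}\Big)-\delta$$
satisfies $u\le-\delta$ everywhere and $u>-2\delta$ on $\partial O$. We have $\theta+\kappa+dd^c(\varphi+u)\ge0$ on $\hat Y'$, since this holds for each $u_j$. Here we allow functions that are identically $-\infty$ on a component.

Put $v=-6\delta\chi$. By (5.3), $\theta+\kappa+dd^c(\varphi+v)\ge0$ on $\hat Y'\cap\{\chi<1\}$, because this set misses $K'$. Define
$$\psi=u\ \text{ on }O,\qquad\psi=\widetilde{\max}(u,v)\ \text{ outside }O.$$
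Here $\widetilde\max$ is a regularized maximum that equals the maximum when its arguments differ by at least $\delta/2$.

On $\partial O$ we have $v=-3\delta<u-\delta$, so the two definitions agree nearby. Outside $O$ the function $\psi$ is smooth. It vanishes outside $\operatorname{supp}\chi$, where $v=0\ge u+\delta$. The required curvature inequality holds everywhere.

It remains to check that $u$ is not identically $-\infty$ near a point of $O$. Every component of $\hat Y'^+$ has infinite degree, so it is noncompact. A component that meets $O$ must therefore meet $\partial O$, and so some $s_j$ is nonzero on it. Thus $\psi$ is a potential. Lemma 3.1 makes it divisorial. ∎

## 6. Proof of Theorem D

We may assume that $\varepsilon$ is rational. Let $\hat X\to X$ be the covering whose fibre over $x$ is the set of all closed subgroups of $\mathrm{GL}(\mathbb V_x)$. Its components correspond to $\Gamma$-conjugacy classes of closed subgroups, which we call *classes*. We pull this covering back to each alteration $\bar Y$ of $(\bar X,D)$.

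For a divisorial potential $\psi$ on $\hat Y^+$, define a function on $\hat Y$ by
$$\Sigma\psi(y,\Lambda)=\sum_{\Delta\subset\Lambda}\psi(y,\Delta).$$
By (3.1), over a small chart the support of $\psi$ lies in finitely many filled trivial sheets $\Delta_1,\dots,\Delta_s$. The set $\{i:\Delta_i\subset\Lambda\}$ is constant on each sheet. So $\Sigma\psi$ has finite type.

The closed group generated by any subset of the $\Delta_i$ is invariant under local monodromy, so it also defines a trivial sheet. Cover $\bar Y$ by compact subsets of finitely many such charts, and take the parts of these filled sheets above them. We obtain:

**(6.1)** *There is a compact set $K\subset\hat Y^+$ with the following property. For each $(y,\Lambda)\in\hat Y$ there is $(y,\Lambda')\in K$ with $\Lambda'\subset\Lambda$, such that $\Sigma\psi$ has the same germ at the two points.*

### The initial potential

Let $D_i$ be the components of $D$, with defining sections $s_i$ and smooth metrics. Choose an integer $m$ such that $\frac\varepsilon2L-\frac1mD$ is ample.

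Consider vectors $a=(a_i)$ of nonnegative integers with $0<\sum a_i\le m$, and connected components $F$ of $\bigcap_{a_i>0}D_i$. Near a point of $F$, the local monodromies $\gamma_i$ commute. Their product $\gamma^a=\prod\gamma_i^{a_i}$ is a well-defined flat automorphism of $\mathbb V$.

If $\gamma^a\ne1$, then $\operatorname{cl}\langle\gamma^a\rangle$ defines a section of $\hat X^+$ over $F$, and hence over a connected neighbourhood of $F$. On the image of this section, take the potential
$$\tfrac12\,\chi_F\log\sum_{a_i>0}\|s_i\|^2,$$
where $\chi_F$ is a cutoff equal to $1$ near $F$ and supported close to $F$. Let $\psi_0$ be the sum of these finitely many potentials.

### Removing the negative curvature

A *state* consists of:

* an alteration $\bar Y$;
* a rational form $\theta\ge0$ with $\frac\varepsilon2L-[\theta]$ big;
* a divisorial potential $\psi$, equal to $\psi_0$ plus a potential, which vanishes at the trivial subgroup;
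* a finite $\Gamma$-stable set $\mathcal N$ of nontrivial closed subgroups.

We start with $\theta=0$, $\psi=\psi_0$ and $\mathcal N=\emptyset$, on an alteration given by Lemma 3.1.

Call a closed group $\Lambda$ *defective* if it contains no member of $\mathcal N$ and the inequality
$$\theta+dd^c\Sigma\psi\ge0\tag{6.2}$$
fails somewhere on the part of $\hat Y$ belonging to its class. The trivial group is not defective.

**Lemma 6.1.** *There is a state with no defective group.*

*Proof.* Consider any state. By (6.1), every defective group contains a defective group from one of the finitely many classes that meet $K$. By Lemma 2.2, no closed group strictly contains a conjugate of itself. It follows that every defective group contains a minimal defective group, and that the minimal ones form a finite set $\mathcal M$ of classes. For a minimal group, (6.1) also shows that (6.2) can fail only at points of $K$.

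We construct the next state. Add the members of the finite classes in $\mathcal M$ to $\mathcal N$. On the part of $\hat Y$ belonging to the infinite classes in $\mathcal M$, every component has infinite degree, because the image of $\pi_1(Y)$ has finite index in $\Gamma$. Apply Proposition 5.1 to this part, with
$$\varphi=\Sigma\psi,\qquad\beta=\tfrac\varepsilon2L-[\theta].$$
We obtain $\kappa$ and $\psi'$ on an alteration. Extend $\psi'$ by zero to the other classes, and replace $(\theta,\psi)$ by $(\theta+\kappa,\psi+\psi')$.

No minimal defective group strictly contains another, so $\Sigma\psi'=\psi'$ on the classes of $\mathcal M$. Hence none of these classes is defective in the new state. If $\Lambda$ contains no group from $\mathcal M$, then it was not defective and $\Sigma\psi'$ vanishes at $\Lambda$, so it is still not defective.

Thus every group that is defective in the new state strictly contains a group from $\mathcal M$.

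Repeat the construction, obtaining finite sets $\mathcal M_1,\mathcal M_2,\dots$ of classes. Suppose that all are nonempty. König's lemma then gives classes $[\Lambda_j]\in\mathcal M_j$ such that each $\Lambda_{j+1}$ strictly contains a conjugate of $\Lambda_j$. Conjugating successively gives an infinite strictly ascending chain. This contradicts Lemma 2.2. ∎

### Conclusion

Take a state with no defective group. Choose an effective $\mathbb Q$-divisor in the class $\frac\varepsilon2L-[\theta]$. Let $Z\subset\bar X$ be the image of its support together with the image of the boundary of $\bar Y$.

Let $f$ be as in the theorem. For a component of $B_f$, let $a_i$ be its multiplicity in $f^*D_i$. The local monodromy around it is $\gamma^a$. Write $B_f=B'+B''$, where $B'$ consists of the components with $\sum a_i\le m$. Then $B''\le\frac1mf^*D$, so $\frac\varepsilon2f^*L-B''$ is pseudoeffective.

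Choose a smooth connected projective $\bar W'$ with a surjective generically finite map $\pi:\bar W'\to\bar W$, such that $f\pi$ lifts to $f':\bar W'\to\bar Y$. The group $\Lambda=\operatorname{cl}(\Gamma_f)$ is normalized by $\Gamma_f$. So
$$u=\Sigma\psi(f'(\cdot),\Lambda)$$
is a well-defined function on $f'^{-1}(Y)$. Near every point of $\bar W'$, it is a finite sum of pullbacks of functions (3.2). Therefore
$$f'^*\theta+dd^cu=[E]+\omega,$$
where $E$ is an effective $\mathbb Q$-divisor and $\omega$ is a smooth form. Since $\Lambda$ contains no member of $\mathcal N$, (6.2) gives $\omega\ge0$. By the choice of $Z$, the class $\frac\varepsilon2\pi^*f^*L-E$ is pseudoeffective.

Near a general point of a component $\{t=0\}$ of $B'$, we have $\operatorname{cl}\langle\gamma^a\rangle\subset\Lambda$. The corresponding term of $\psi_0$ thus occurs in $u$, and all the other terms are bounded above. So $u\le\log|t\circ\pi|+O(1)$ there. This gives $\pi_*E\ge(\deg\pi)B'$. Pushing forward, we find that $\frac\varepsilon2f^*L-B'$ is pseudoeffective. Theorem D follows. ∎

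## 7. Variations of Hodge structure

We use the following known results.

1. The monodromy of a variation is semisimple, and its connected algebraic monodromy group is semisimple. The invariant sections form a constant subvariation [De, §4.2], [Sch, §7].
2. The Lie algebra of the algebraic monodromy group defines a subvariation of $\operatorname{End}\mathbb V$ [An, Theorem 1].
3. A variation extends across a normal crossing divisor around which its monodromy is trivial [Sch, §4].
4. A period map to an arithmetic quotient factors as a dominant algebraic map followed by a closed immersion [BBT, Theorem 1.1].
5. On a normal crossing compactification $(\bar X,D)$, the Griffiths line bundle extends to a $\mathbb Q$-line bundle $\lambda$, compatibly with pullback. Suppose the period map is generically immersive. Then $\lambda$ is big, and $K_{\bar X}+D-c_0\lambda$ is pseudoeffective, where $c_0>0$ depends only on the Hodge numbers. This is the Arakelov inequality in the form of [Br, Theorem 1.6 and §2].

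**Proposition 7.1.** *In the setting of Theorem D, suppose $\mathbb V$ is a variation with generically immersive period map. There are $Z$ and $\mathcal N$ as in that theorem with the following property. If $f$ is generically finite onto its image, $f(\bar W)\not\subset Z$, and $\operatorname{cl}(\Gamma_f)$ contains no member of $\mathcal N$, then $\bar W$ is of general type.*

*Proof.* Write $\lambda\equiv c_1L+E$ with $c_1>0$ and $E$ effective. Apply Theorem D with $\varepsilon=c_0c_1/2$. Enlarge $Z$ to contain the support of $E$ and the locus where the period map is not immersive.

After blowing up $\bar W$, we may assume that $f^{-1}(D)$ is a simple normal crossing divisor. By (3), the variation $f^*\mathbb V$ extends to $\bar W\setminus B_f$. By (5), $K_{\bar W}+B_f-c_0c_1f^*L$ is pseudoeffective. Hence so is $K_{\bar W}-\varepsilon f^*L$. Since $f^*L$ is big, $K_{\bar W}$ is big. ∎

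### Proof of Theorem B

Let $\Gamma$ be the monodromy group of $\mathbb V$ and $G$ its Zariski closure. By (1) and Lemma 2.3, it suffices to show that the groups $\Gamma_C$ form a $\Gamma$-bounded family. Removing finitely many points from $C$ does not change $\Gamma_C$.

**Rational curves.** We first treat $d=1$, by induction on $\dim G+\dim S$. The case $\dim G=0$ is trivial.

Curves contained in a fixed proper closed subset of $S$ are handled by induction, after stratifying that subset by smooth varieties. We may therefore shrink $S$.

Put $\mathfrak g=\operatorname{Lie}G$. The adjoint representation of $G$ has finite kernel. By (2) and Lemma 2.4, we may replace $\mathbb V$ by the adjoint variation. Then $G\subset\operatorname{Aut}\mathfrak g$, so $G^0$ has trivial centralizer in $G$. In particular:

**(7.1)** *A finite subgroup of $G$ normalized by a finite index subgroup of $\Gamma$ is trivial.*

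Let $T$ be the period image given by (4). Let $X$ be a smooth variety whose function field is the algebraic closure of $\mathbb C(T)$ in $\mathbb C(S)$. After shrinking both varieties, $S\to X$ is a smooth, topologically locally trivial fibration with connected fibres.

The Hodge structure is locally constant along the fibres. So the monodromy group of a fibre is finite, and it is normal in $\Gamma$. By (7.1) it is trivial. The variation therefore descends to $X$, with the same monodromy group and a generically immersive period map. It suffices to treat rational curves in $X$.

Apply Proposition 7.1 on a compactification of $X$. Constant curves have trivial monodromy, and curves in $Z$ are handled by induction. Since $\mathbb P^1$ is not of general type, for every other rational curve the group $\operatorname{cl}(\Gamma_C)$ contains a member of $\mathcal N$.

Let $\Theta$ be the group generated by all the members of $\mathcal N$ contained in $\operatorname{cl}(\Gamma_C)$. There are finitely many possibilities for $\Theta$, so we fix one. It is a nontrivial subgroup of $G(\mathbb Z)$. It is normalized by $\Gamma_C$ and by a finite index subgroup of $\Gamma$. By (7.1), $G_1=H_\Theta$ is a nontrivial normal subgroup of $G^0$.

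The normalizer $\Gamma_1$ of $G_1$ in $\Gamma$ has finite index and contains $\Gamma_C$. So $C$ lifts to the corresponding finite étale cover $X_1\to X$. On $X_1$ the ideal $\mathfrak g_1=\operatorname{Lie}G_1$ defines a subvariation. Indeed, the Hodge structure acts on $\mathfrak g$ through a connected group of Lie algebra automorphisms, and such a group preserves every ideal.

The quotient variation $\mathfrak g/\mathfrak g_1$ has an algebraic monodromy group of smaller dimension. By induction, the images of the groups $\Gamma_C$ in it form a bounded family. Lemma 2.4, applied to $\Gamma_1$ and $\Theta_1=\Theta\cap G_1$, completes the case $d=1$.

**Arbitrary gonality.** We use a form of Weil restriction, as in [LY]. It suffices to consider curves with a map to $\mathbb P^1$ of degree exactly $d$. Put
$$S_d=\{(s_i,t_i)\in(S\times\mathbb A^1)^d:\ t_i\text{ distinct}\}/\mathfrak S_d .$$
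This is a smooth connected quasi-projective variety. It carries the variation with fibre $\bigoplus\mathbb V_{s_i}$, whose monodromy lies in $\Gamma^d\rtimes\mathfrak S_d$.

Choose a function $t$ generating $\mathbb C(C)$ over $\mathbb C(\mathbb P^1)$. Taking fibres of $C\to\mathbb P^1$ then gives a rational curve in $S_d$. Let $\Delta$ be its monodromy group. For any index $i$, the $i$-th projection of the stabilizer of $i$ in $\Delta$ is a $\Gamma$-conjugate of $\Gamma_C$. This remains true after conjugating $\Delta$ in $\Gamma^d\rtimes\mathfrak S_d$.

By the case $d=1$, we may assume that $\operatorname{cl}(\Delta)$ contains a group $\Theta$ from a finite list, with Zariski closure $H_\Delta\subset G^d$. The stabilizer of the index $1$ is open in $\overline\Delta$ and contains $\Theta$. Hence, up to conjugation, $\mathrm{pr}_1\Theta$ lies in $\operatorname{cl}(\Gamma_C)$. Its Zariski closure is $\mathrm{pr}_1H_\Delta=H_{\Gamma_C}$. So the family is bounded. ∎

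### Proof of Theorem A

Let $S$ be the moduli space of principally polarized abelian varieties of dimension $8g$ with a basis of the Lie algebra. These objects have no nontrivial automorphisms. Thus $S$ is a smooth connected quasi-projective variety with a universal family. Concretely, it is the quotient of the frame bundle at level $3$ by a free action of a finite group.

By Zarhin's trick [Za], $A^\sharp=(A\times A^\vee)^4$ has a principal polarization over $\mathbb C(B)$. It is therefore pulled back from $S$ on an open subset of $B$. By Theorem B, the group $\Lambda=\operatorname{cl}(\Gamma_{A^\sharp})$ belongs to a finite list, up to a change of basis.

Fix $\Lambda$. By (1), the ring $\mathcal O$ spanned by $\Lambda$ is an order in a semisimple $\mathbb Q$-algebra. The summand $H_1(A,\mathbb Z)$ of $H_1(A^\sharp,\mathbb Z)$ is an $\mathcal O$-lattice of rank $2g$. By the Jordan–Zassenhaus theorem there are finitely many such lattices up to isomorphism. The lattice determines $\overline\Gamma_A$, as the closure of the image of $\Lambda$.

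Take the $\Lambda_i$ to be representatives of the groups $\operatorname{cl}(\Gamma_A)$. They are arithmetic by (1) and Lemma 2.1. ∎

### Proof of Theorem C

Suppose there are varieties $W_j$ as in the theorem, not of general type, whose indices tend to infinity. Choose a minimal closed subset $T$ of the coarse moduli space that contains the images of infinitely many $W_j$, and keep only those $W_j$. Then $T$ is irreducible, and each proper closed subset of $T$ contains only finitely many of the images.

Zariski dense monodromy forces the geometric generic fibre over $W_j$ to have automorphism group $\{\pm1\}$. So $T$ has a smooth dense open subset $X$ on which the automorphism group is $\{\pm1\}$. The variation $\operatorname{End}H_1$ is defined on $X$. Its period map is generically immersive, and its monodromy is Zariski dense in the adjoint group of $\mathrm{Sp}_{2g}$.

Apply Proposition 7.1 to smooth projective models of the $W_j$. For large $j$, the closure of the adjoint monodromy group of $W_j$ contains a member of the finite set $\mathcal N$. The adjoint group is simple, so that member is Zariski dense in it. By Lemma 2.4 the groups $\Gamma_{W_j}$ form a bounded family. By Lemma 2.1 their indices are bounded, a contradiction. ∎

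## 8. Proofs of the corollaries

**Corollary 1(a).** The index bound is immediate from Theorem A. The group $\mathrm{Sp}_{2g}(\mathbb Z)$ is dense in $\mathrm{Sp}_{2g}(\hat{\mathbb Z})$. The group $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. ∎

**Corollary 1(b).** Put $\Lambda=\operatorname{cl}(\Gamma_{A\times A'})$ and $E=\operatorname{End}H_1(A\times A',\mathbb Z)$. Choose generators $\gamma_1,\dots,\gamma_s$ of $\Lambda$, and define
$$\partial:E\to E^s,\qquad\partial x=(\gamma_ix\gamma_i^{-1}-x)_i.$$
By Theorem A in dimension $2g$, these data can be taken from a finite list. So an integer $e=e(g,d)$ kills the torsion of $\operatorname{coker}\partial$.

Lift the isomorphism $A[m]\cong A'[m]$ to an element
$$x\in\operatorname{Hom}(H_1(A,\mathbb Z),H_1(A',\mathbb Z))\subset E .$$
Then $\partial x=my$ for some $y$. Hence $ey=\partial x'$ for some $x'$, and $ex-mx'$ is invariant. Its component $F$ in $\operatorname{Hom}(H_1(A,\mathbb Z),H_1(A',\mathbb Z))$ is invariant and satisfies
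$$\det F\equiv e^{2g}\det x\pmod m.$$
Since $\det x$ is a unit modulo $m$, we get $\det F\ne0$ when $m>e^{2g}$. So the rational local systems are isomorphic.

Now suppose the commutant $R$ is a product of totally real fields. By (1), both $R$ and the space $I$ of invariant rational homomorphisms carry Hodge structures of weight zero. The space $I$ is free of rank one over $R$.

The Hodge circle acts on $R\otimes\mathbb R\cong\mathbb R^b$ by algebra automorphisms, hence trivially. It therefore acts on $I\otimes\mathbb R$ through $(\mathbb R^\times)^b$, hence trivially again. So $F$ is a morphism of variations, and it comes from an isogeny [De, §4.4]. ∎

The same argument with $E=H_1(A,\mathbb Z)$ bounds the torsion of $A(\mathbb C(B))$ when $A$ has no constant part. Thus Theorem A contains the torsion theorem of [LY], which we have not used.

**Corollary 2.** Let $J$ be a subgroup of the arithmetic monodromy group modulo $m$ that meets $\mathrm{Sp}_{2g}(\mathbb Z/m)$ in index greater than $c(g,2d)$. Let $U_J\to U$ be the associated finite étale cover. A point $t$ with Galois image conjugate to $J$ lifts to a point of $U_J$ over $k(t)$.

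Each geometric component of $U_J$ still has Zariski dense monodromy. By Corollary 1(a), it has gonality greater than $2d$. By the theorem of Faltings and Frey [Fr, Proposition 2], such a curve has finitely many points of degree at most $d$ over any number field. There are finitely many $J$, so the result follows. ∎

## References

[Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, IMRN (1996), no. 20.

[AG] A. Andreotti, H. Grauert, *Théorèmes de finitude pour la cohomologie des espaces complexes*, Bull. Soc. Math. France 90 (1962).

[An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).

[BBT] B. Bakker, Y. Brunebarbe, J. Tsimerman, *o-minimal GAGA and a conjecture of Griffiths*, Invent. Math. 232 (2023).

[Br] Y. Brunebarbe, *Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures*, arXiv:2007.12965.

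[BT1] B. Bakker, J. Tsimerman, *$p$-torsion monodromy representations of elliptic curves over geometric function fields*, Ann. of Math. 184 (2016).

[BT2] B. Bakker, J. Tsimerman, *The geometric torsion conjecture for abelian varieties with real multiplication*, J. Differential Geom. 109 (2018).

[CH] A. Cojocaru, C. Hall, *Uniform results for Serre's theorem for elliptic curves*, IMRN (2005), no. 50.

[CT] A. Cadoret, A. Tamagawa, *A uniform open image theorem for $\ell$-adic representations I, II*, Duke Math. J. 161 (2012) and 162 (2013).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[EHK] J. Ellenberg, C. Hall, E. Kowalski, *Expander graphs, gonality and variation of Galois representations*, Duke Math. J. 161 (2012); arXiv:1008.3675.

[Fa] G. Faltings, *Arakelov's theorem for abelian varieties*, Invent. Math. 73 (1983).

[Fr] G. Frey, *Curves with infinitely many points of fixed degree*, Israel J. Math. 85 (1994).

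[GG] Z. Gao, K. Gu, *Uniformity in rational torsion and small points on abelian varieties*, arXiv:2608.22285.

[HT] J.-M. Hwang, W.-K. To, *Uniform boundedness of level structures on abelian varieties over complex function fields*, Math. Ann. 335 (2006).

[LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Me] S. Memariansorkhabi, *Sparsity of rational points on torsion level covers of Hilbert modular varieties*, arXiv:2609.30033.

[Na] A. Nadel, *The nonexistence of certain level structures on abelian varieties over complex function fields*, Ann. of Math. 129 (1989).

[No] M. Nori, *On subgroups of $\mathrm{GL}_n(\mathbb F_p)$*, Invent. Math. 88 (1987).

[NR] T. Napier, M. Ramachandran, *The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of Kähler manifolds*, J. Amer. Math. Soc. 11 (1998).

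[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[Sch] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[Za] Yu. Zarhin, *A finiteness theorem for unpolarized Abelian varieties over number fields with prescribed places of bad reduction*, Invent. Math. 79 (1985).
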